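\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{mainthm}{Theorem~\ref{main}}
\newtheorem*{maincor}{Corollary~\ref{knots}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\bg}{\boldsymbol{\gamma}}

\title{Compressions of Pseudo-Anosov Homeomorphisms\\ and a Volume Gap for Ribbon Concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
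\maketitle

\begin{abstract}
We prove that every proper ribbon predecessor of a hyperbolic fibered knot has volume smaller by at least a universal constant, and has strictly smaller dilatation. The constant can be taken to be $10^{-8}$, whatever the genus. The corresponding non-strict inequalities are due to Agol and Ren. Our results hold more generally for compressions of pseudo-Anosov homeomorphisms. As an application we obtain, in every genus at least two, homeomorphisms that do not compress in any finite cover.
\end{abstract}

\chapter{Introduction}

Volume is one of the most useful measures of the complexity of a 3-manifold. It cannot increase under a map of degree one or under Dehn filling. For hyperbolic manifolds these inequalities are also rigid. By theorems of Gromov and Thurston \cite[Chapter 6]{Th}, a degree-one map between closed hyperbolic 3-manifolds of equal volume is homotopic to an isometry, and Dehn filling always loses some volume. The amount lost in a Dehn filling can, however, be as small as one likes.

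Ribbon concordance is a four-dimensional way of saying that one knot is simpler than another. Gordon \cite{Go} asked whether volume respects it, and Agol and Ren \cite{AR} recently showed that it does for fibered knots. In this paper we show that their inequality is rigid too, in a stronger sense than the inequality for Dehn filling. Passing from a hyperbolic fibered knot to a simpler knot always costs a definite amount of volume, and that amount does not depend on the knots.

\section{Preliminaries}

Throughout, $\Sigma$ is a compact, connected, oriented surface of negative Euler characteristic, possibly with boundary. Homeomorphisms of surfaces and of compression bodies preserve orientation.

A \emph{compression body} $C$ is obtained from $\Sigma\times[0,1]$ by attaching 2-handles along disjoint curves in the interior of $\Sigma\times\{0\}$ and filling any resulting spheres with balls. Its boundary consists of the \emph{exterior boundary} $\Sigma=\Sigma\times\{1\}$, the \emph{vertical boundary} $\partial\Sigma\times[0,1]$, and the \emph{interior boundary} $\Sigma_0$. The last of these may be disconnected or empty.

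\begin{definition}
A homeomorphism $f$ of $\Sigma$ \emph{compresses} to a homeomorphism $f_0$ of $\Sigma_0$ if some homeomorphism $\Phi$ of $C$ restricts to $f$ on $\Sigma$ and to $f_0$ on $\Sigma_0$. The compression is \emph{proper} if $C$ is not a product and no component of $\Sigma_0$ is a disk.
\end{definition}

We write $\|N\|$ for the simplicial volume of a compact oriented 3-manifold $N$ relative to its boundary, and $v_3=1.0149\ldots$ for the volume of a regular ideal tetrahedron in $\HH$. If $M_h$ is the mapping torus of a surface homeomorphism $h$, we put
\[
\vol(h):=v_3\|M_h\|.
\]
When $h$ is isotopic to a pseudo-Anosov map, this is the hyperbolic volume of the interior of $M_h$.

The \emph{dilatation} $\lambda(h)$ is the largest stretch factor of a pseudo-Anosov or Anosov piece in the Nielsen--Thurston decomposition of $h$, and is $1$ if there is no such piece. Pieces that are permuted are handled by the rule $\lambda(h^n)=\lambda(h)^n$. We use two standard consequences of the theory in \cite{FLP}. First, every eigenvalue of $h$ on first homology has modulus at most $\lambda(h)$. Second, if $\lambda(h)>1$, then for any Riemannian metric there are a closed curve $\alpha$ and a constant $a_0>0$ such that
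\begin{equation}\label{growth}
\text{every curve homotopic to $h^n(\alpha)$ has length at least $a_0\lambda(h)^n$,}\qquad n\ge0.
\end{equation}
The volume and dilatation of a fibered knot are those of its monodromy.

Finally, fix a non-principal ultrafilter $\omega$ on the positive integers. For a bounded sequence $(a_j)$ put
\[
\Av_j a_j:=\lim_{n\to\omega}\frac1n\sum_{j=1}^n a_j .
\]
This average is linear, positive, and unchanged by shifting the index.

\section{Introductory examples}

For knots in $S^3$ we write $J\le K$ if there is a ribbon concordance from $J$ to $K$. This is a smooth annulus in $S^3\times[0,1]$ joining $J\times\{0\}$ to $K\times\{1\}$, on whose interior the height function is Morse and has no local maxima. We then call $J$ a \emph{predecessor} of $K$.

\begin{ex}
Plumbing the fiber of the square knot onto the fiber of the figure-eight knot gives a ribbon concordance from the figure-eight knot to $9_{24}$ or its mirror \cite[Section 3]{AR}. Both knots are fibered and hyperbolic. The monodromy of the larger knot, on a surface of genus three, compresses properly to that of the smaller.
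\end{ex}

The next two examples account for the hypotheses of our results.

\begin{ex}\label{sum}
Let $J$ be a fibered knot and $T$ a trefoil. Then $J\le J\#T\#(-T)$. The trefoil has volume zero and periodic monodromy, so these two knots have the same volume and the same dilatation. Strict inequalities therefore fail without an assumption such as hyperbolicity of the larger knot.
\end{ex}

\begin{ex}
Let $f$ be pseudo-Anosov, and attach a 2-handle along a curve parallel to an invariant component of $\partial\Sigma$. The interior boundary is the disjoint union of a disk and the capped-off surface, and the effect on the mapping torus is a Dehn filling. If the invariant foliations have at least two prongs at that boundary component, then the dilatation does not change. This is why a proper compression is not allowed to produce disks.
\end{ex}

\section{Model for $C$}\label{model}

The notation of this section is used for the rest of the paper. Suppose that $f$ is isotopic to a pseudo-Anosov map, that $\Phi$ is a proper compression of $f$ to $f_0$, and that $\Sigma_0\ne\emptyset$.

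Turning the handles upside down, $C$ is $\Sigma_0\times[0,1]$ with at least one 1-handle attached. It deformation retracts onto a space $Y$ consisting of $\Sigma_0$ and finitely many disjoint arcs with endpoints on $\Sigma_0$. If $S_1,\ldots,S_m$ are the components of $\Sigma_0$, then
\[
G:=\pi_1(C)=\pi_1(S_1)*\cdots*\pi_1(S_m)*F_k,\qquad m+k\ge2,
\]
where $F_k$ is free of rank $k$ and each $\pi_1(S_i)$ is infinite. In particular $G$ is torsion-free and non-abelian.

A \emph{sheet} is a component of the preimage of $\Sigma_0$ in the universal cover $\tilde C$. Let $X$ be the set of sheets. It is the vertex set of a tree $\mathcal T$ whose edges are the lifts of the arcs of $Y$. The group $G$ acts on $\mathcal T$ with trivial edge stabilizers. The stabilizer of a sheet is a proper free factor, so
\begin{equation}\label{orbits}
\text{every $G$-orbit in $X$ is infinite.}
\end{equation}

Let $M$, $M_0$ and $W$ be the mapping tori of $f$, $f_0$ and $\Phi$. Put $\Gamma=\pi_1(M)$ and $Q=\pi_1(W)$. There is an exact sequence
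\[
1\longrightarrow G\longrightarrow Q\overset{\varphi}{\longrightarrow}\Z\longrightarrow1,
\]
and $Q$ acts on $\tilde C$, with $q$ acting as a lift of $\Phi^{\varphi(q)}$. Fix $t\in Q$ with $\varphi(t)=1$. The stabilizer in $Q$ of a point of $\tilde C$ meets $G$ trivially, so it is cyclic.

The group $Q$ permutes the sheets, although it need not preserve the edges of $\mathcal T$. Its orbits in $X$ correspond to the components of $M_0$, and the stabilizer $Q_v$ of a sheet $v$ is the fundamental group of the corresponding component. Since $\pi_1(\Sigma)\to G$ is onto, so is $\Gamma\to Q$. We use this map to let $\Gamma$ act on $\tilde C$ and $X$, and to define $\varphi$ on $\Gamma$.

For a sheet $v$, each component of $\tilde Y-v$ is attached to $v$ at a single point. Retracting $\tilde C$ to $\tilde Y$ and then collapsing each such component to its point of attachment gives a \emph{projection}
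\[
\pi_v:\tilde C\to v .
\]
It is the identity on $v$, it is constant on every other sheet, and $\pi_{gv}(gz)=g\pi_v(z)$ for $g\in G$. For $j\in\Z$ put $\pi_v^j(z):=t^j\pi_{t^{-j}v}(t^{-j}z)$. Then
\begin{equation}\label{equiv}
\pi^{j+\varphi(q)}_{qv}(qz)=q\,\pi^j_v(z)\qquad(q\in Q).
\end{equation}

\begin{lemma}\label{unique}
Given $j$ and three points of $\tilde C$, there is at most one sheet $v$ such that $\pi_v^j$ takes three distinct values on them.
\end{lemma}

\begin{proof}
By \eqref{equiv} we may take $j=0$. Let $v\ne v'$. Let $U$ be the component of $\tilde Y-v$ containing $v'$, and $U'$ the component of $\tilde Y-v'$ containing $v$. Then $U\cup U'=\tilde Y$, so two of the three points retract into $U$ or two retract into $U'$. But $\pi_v$ is constant on $U$ and $\pi_{v'}$ is constant on $U'$.
\end{proof}

\begin{definition}
A sheet $v$ is the \emph{$j$-center} of a quadruple of points of $\tilde C$ if $\pi^j_v$ takes four distinct values on it.
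\end{definition}

A quadruple need not have a $j$-center. By Lemma~\ref{unique} it has at most one, and if two quadruples with three entries in common both have $j$-centers, then those centers agree.

\chapter{Ribbon concordance and its monotone invariants}

\section{Gordon's question}

Gordon conjectured that $\le$ is a partial order, and Agol \cite{Ag} proved it. Gordon also asked whether $J\le K$ implies that the simplicial volume of $J$ is at most that of $K$ \cite[Question 6.4]{Go}.

For fibered knots this becomes a question about surfaces. A predecessor of a fibered knot is fibered, by work of Silver \cite{Si} and Kochloukova \cite{Ko}. The following consequence of \cite{CG} is contained in \cite[Theorem 1.7]{AR}.

\begin{theorem}[Casson--Gordon]\label{cg}
If $J\le K$ are fibered knots, then the monodromy of $K$ compresses to that of $J$, by a homeomorphism that is the identity on the vertical boundary.
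\end{theorem}

Casson and Long \cite{CL} showed that a pseudo-Anosov map has only finitely many minimal compressions. Baldwin and Sivek \cite{BS} used Floer homology to bound the volume and dilatation of fibered predecessors. The sharpest comparison that we know of, and the closest work to ours, is \cite[Theorems 1.4 and 1.5]{AR}.

\begin{theorem}[Agol--Ren]\label{ar}
If $K$ is fibered and $J\le K$, then $\vol(J)\le\vol(K)$ and $\lambda(J)\le\lambda(K)$.
\end{theorem}

This leaves open the matter of rigidity. In view of Example~\ref{sum} we formulate it as follows.

\begin{problem}\label{problem}
Let $K$ be a hyperbolic fibered knot and let $J\le K$, $J\ne K$. Can equality hold in either part of Theorem~\ref{ar}? If not, can $\vol(K)-\vol(J)$ be arbitrarily small?
\end{problem}

Volumes of hyperbolic 3-manifolds do not form a discrete set, so an answer to the first question does not settle the second.

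\section{Statement of results}

We answer both questions in the negative.

\begin{mainthm}
Suppose that $f$ is isotopic to a pseudo-Anosov map and compresses properly to $f_0$. Then
\[
\vol(f_0)\le\vol(f)-10^{-8}\qquad\text{and}\qquad\lambda(f_0)<\lambda(f).
\]
\end{mainthm}

\begin{maincor}
If $K$ is a hyperbolic fibered knot, $J\le K$ and $J\ne K$, then $\vol(J)\le\vol(K)-10^{-8}$ and $\lambda(J)<\lambda(K)$.
\end{maincor}

The smaller knot need not be hyperbolic. No effort has been made to optimize the constant.

The proof for volume has two parts. In Chapter~\ref{cohomology} we show that a large regular tetrahedron in $M$ contributes to $\|M_0\|$ only if its vertices have a center. In Chapter~\ref{volume} we show that a definite measure of tetrahedra have none. Tetrahedra that share a face have the same center, so otherwise the centers in a random tessellation of $\HH$ would give an almost invariant probability measure on $X$. We prove that there is no such measure. Dilatation is treated in Chapter~\ref{dilatation}, using the same projections.

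Several ingredients are borrowed. Extending bounded cocycles by projecting to the vertices of a tree follows Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti \cite{BBFIPP}. Averaging over the monodromy is the device of Agol and Ren, after Gromov \cite{Gr}. Smearing, and reflecting regular tetrahedra in their faces, come from the Gromov--Thurston proof of Mostow rigidity \cite{Th}. Lemma~\ref{gap} is a uniform spectral gap of the kind studied by Shalom \cite{Sh}. Chapter~\ref{dilatation} is modeled on the fact that the attracting lamination of a fully irreducible automorphism is not carried by a proper free factor \cite{BFH}.

\chapter{Bounded cohomology and centers}\label{cohomology}

\section{Basic facts}

All coefficients are real. We need three known results.

\begin{itemize}
\item[(B1)] If a group $H$ acts on a set $Z$ with amenable stabilizers, then the complex of bounded, alternating, $H$-invariant functions on $Z^{n+1}$ computes $H^n_b(H)$ isometrically. Equivariant maps between such sets induce the natural maps on bounded cohomology. See \cite[Chapter 4]{Fr}.

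\item[(B2)] For a connected countable CW complex $N$ there is a natural isometric isomorphism $H^3_b(N)\cong H^3_b(\pi_1N)$ \cite{Gr}. If each component of a subcomplex $V$ has amenable fundamental group, then $H^3_b(N,V)\to H^3_b(N)$ is an isometric isomorphism \cite[Theorem 2]{BBFIPP}. So if $N$ is a compact oriented 3-manifold whose boundary is empty or a union of tori, a class $\beta\in H^3_b(N)$ can be evaluated on the relative fundamental class $[N]$. By duality, $\|N\|=\sup\{\langle\beta,[N]\rangle:\|\beta\|<1\}$.
\end{itemize}

For the third, identify the interior of $M$ with $\Gamma\backslash\HH$. Let $\I$ be the full isometry group of $\HH$, and let $\sgn(g)=\pm1$ record whether $g\in\I$ preserves orientation. The group $\I$ is unimodular. Normalize its Haar measure so that $g\mapsto gx$ pushes it forward to hyperbolic volume. Then $\Gamma\backslash\I$ has total measure $\vol(f)$. A tiling by Dirichlet domains gives a $\Gamma$-equivariant Borel map $\HH\to\Gamma$, written $x\mapsto[x]$, which is constant on the interior of each tile.

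\begin{itemize}
\item[(B3)] If $u$ is a bounded $\Gamma$-invariant cocycle on $\Gamma^4$, then for all $x_0,\ldots,x_3\in\HH$,
\[
\int_{\Gamma\backslash\I}\sgn(g)\,u([gx_0],\ldots,[gx_3])\,dg=\langle[u],[M]\rangle\cdot\operatorname{Vol}(x_0,\ldots,x_3),
\]
where $\operatorname{Vol}$ is the signed volume of the geodesic tetrahedron.
\end{itemize}

For closed $M$ this is Thurston's smearing formula. In general, the left side divided by $\vol(f)$ is the transfer of $u$ to $\I$. The computation of the transfer in \cite[Section 3]{BBI}, which allows cusps, shows that the two sides are cohomologous as continuous $\sgn$-equivariant cocycles on $\HH$. They are then equal. Indeed, any three points are fixed by a reflection, so every $\sgn$-equivariant function of three points is zero.

\section{Extending cocycles from the sheets}

Fix $z_*\in\tilde C$. By the $j$-center of $(\gamma_0,\ldots,\gamma_3)\in\Gamma^4$ we mean that of $(\gamma_0z_*,\ldots,\gamma_3z_*)$. Define $\nu:\Gamma^4\to[0,1]$ by
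\[
\nu(\gamma_0,\ldots,\gamma_3):=\Av_j\,\mathbf 1\big[(\gamma_0,\ldots,\gamma_3)\text{ has a $j$-center}\big].
\]
By \eqref{equiv}, $\nu$ is $\Gamma$-invariant.

\begin{proposition}\label{extension}
For each $\theta>0$ there is a $\Gamma$-invariant cocycle $u$ on $\Gamma^4$ such that $|u|\le\nu$ pointwise and $\langle[u],[M]\rangle\ge\|M_0\|-\theta$.
\end{proposition}

\begin{proof}
Let $V\subset W$ be the mapping torus of the vertical boundary. Its components are thickened tori. Orient $M_0$ so that $[M_0]$ and $[M]$ have the same image in $H_3(W,V)$.

Choose $\beta_0\in H^3_b(M_0)$ of norm less than $1$ with $\langle\beta_0,[M_0]\rangle\ge\|M_0\|-\theta$. Pick one sheet $v$ in each $Q$-orbit. By (B1), the restriction of $\beta_0$ to the corresponding component of $M_0$ is represented by an alternating $Q_v$-invariant cocycle $b_v:v^4\to[-1,1]$. Translating by $Q$ gives a $Q$-equivariant family $(b_v)_{v\in X}$. Put
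\[
e_j(z_0,\ldots,z_3):=\sum_{v\in X}b_v\big(\pi^j_vz_0,\ldots,\pi^j_vz_3\big).
\]
Because $b_v$ is alternating, the term indexed by $v$ vanishes unless $v$ is the $j$-center of the quadruple. Thus at most one term is nonzero. It follows that $e_j$ is an alternating cocycle on $\tilde C$, that $|e_j|\le1$, and that $e_j$ vanishes on quadruples with no $j$-center. Its restriction to each sheet $v$ is $b_v$.

By \eqref{equiv}, $e_{j+\varphi(q)}(qz_0,\ldots,qz_3)=e_j(z_0,\ldots,z_3)$. Hence $e:=\Av_je_j$ is a $Q$-invariant cocycle. By (B1) and (B2) it defines a class in $H^3_b(W,V)$ whose restriction to $M_0$ is $\beta_0$. The restriction of this class to $M$ is represented by
\[
u(\gamma_0,\ldots,\gamma_3):=e(\gamma_0z_*,\ldots,\gamma_3z_*).
\]
So $\langle[u],[M]\rangle=\langle\beta_0,[M_0]\rangle$, and $|u|\le\nu$ by construction.
\end{proof}

\section{The defect}

Fix a regular ideal tetrahedron $\Delta\subset\HH$ with vertices $\xi_0,\ldots,\xi_3$. Let $x_i(r)$ be the point at distance $r$ from the barycenter of $\Delta$ on the ray to $\xi_i$. Number the vertices so that $\operatorname{Vol}(x_0(r),\ldots,x_3(r))$ is positive. This volume tends to $v_3$ as $r\to\infty$. For $g\in\I$ put
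\[
\bg_r(g):=\big([gx_0(r)],\ldots,[gx_3(r)]\big)\in\Gamma^4 .
\]

\begin{definition}
The \emph{defect} at scale $r$ is
\[
\delta(r):=\int_{\Gamma\backslash\I}\big(1-\nu(\bg_r(g))\big)\,dg .
\]
\end{definition}

\begin{corollary}\label{reduction}
$\vol(f_0)\le\vol(f)-\liminf_{r\to\infty}\delta(r)$.
\end{corollary}

\begin{proof}
Apply (B3) to the cocycle of Proposition~\ref{extension}. This gives
\[
(\|M_0\|-\theta)\operatorname{Vol}(x_0(r),\ldots,x_3(r))\le\int_{\Gamma\backslash\I}\nu(\bg_r(g))\,dg=\vol(f)-\delta(r).
\]
The right side does not depend on $\theta$. Let $\theta\to0$ and then $r\to\infty$.
\end{proof}

\chapter{Compression bodies and volume}\label{volume}

The goal of this chapter is the following estimate.

\begin{proposition}\label{defect}
$\liminf_{r\to\infty}\delta(r)\ge10^{-8}$.
\end{proposition}

\section{The behavior of measures on the set of sheets}

We regard probability measures on the countable set $X$ as elements of $\ell^1(X)$. It is essential that the constant in the next lemma does not depend on the generating set.

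\begin{lemma}\label{gap}
Let $S$ be any generating set of $Q$ and $\mu$ any probability measure on $X$. Then $\|s\mu-\mu\|_1>1/20$ for some $s\in S$.
\end{lemma}

\begin{proof}
We first claim that if $h,h'\in G$ satisfy
\begin{equation}\label{small}
\|h\mu-\mu\|_1+\|h'\mu-\mu\|_1\le\tfrac12,
\end{equation}
then $H=\langle h,h'\rangle$ is cyclic or fixes a sheet.

Suppose that it does neither. By Kurosh's theorem, $H$ is the free product of a free group and of its nontrivial sheet stabilizers, one for each $H$-orbit. By Grushko's theorem the ranks of these factors add up to at most two. Since $G$ is torsion-free, it follows that $H$ is free of rank two and that its sheet stabilizers are cyclic. In particular $h,h'$ is a free basis.

As the stabilizers are amenable, $\ell^2(X)$ is weakly contained in the regular representation of $H$. By Kesten's computation \cite{Ke}, the operator $h+h^{-1}+h'+h'^{-1}$ therefore has norm at most $2\sqrt3$ on $\ell^2(X)$. Apply this to the unit vector $w=\sqrt\mu$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$, the left side of \eqref{small} is at least
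\[
\|hw-w\|_2^2+\|h'w-w\|_2^2\ge4-2\sqrt3>\tfrac12 .
\]
This proves the claim.

Now suppose that every $s\in S$ moves $\mu$ by at most $1/20$. The group $Q$ is non-abelian, so some commutator $h$ of two elements of $S$ is nontrivial. It lies in $G$ and moves $\mu$ by at most $4/20$. For any $s\in S$ the conjugate $shs^{-1}\in G$ moves $\mu$ by at most $6/20$. By the claim, $\langle h,shs^{-1}\rangle$ is cyclic or fixes a sheet.

Assume that $h$ fixes a sheet $v$. It fixes only one, because edge stabilizers in $\mathcal T$ are trivial. In either alternative, $shs^{-1}$ then fixes $v$. But the only sheet that $shs^{-1}$ fixes is $sv$. So $sv=v$ for all $s\in S$, contrary to \eqref{orbits}.

Otherwise $h$ translates along an axis in $\mathcal T$. Since $G$ is torsion-free and acts freely on edges, the stabilizer $Z$ of this axis in $G$ is infinite cyclic and equals the centralizer of $h$ in $G$. The element $shs^{-1}$ commutes with $h$, so it is a nontrivial element of $Z$ and its centralizer in $G$ is also $Z$. Thus $sZs^{-1}=Z$ for all $s\in S$, and $Z$ is normal in $Q$. Then $G$ preserves the axis and $G=Z$. This is impossible, as $G$ is non-abelian.
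\end{proof}

\section{Random tessellations}

Let $\Delta_k$ be the face of $\Delta$ opposite $\xi_k$, and let $\iota_k$ be the reflection in it. All dihedral angles of $\Delta$ are $\pi/3$, so $\iota_0,\ldots,\iota_3$ generate a discrete group $\Lambda$ with fundamental domain $\Delta$. Each $g\in\I$ thus determines a tessellation of $\HH$ by the tetrahedra $g'\Delta$, $g'\in g\Lambda$.

Fix a sheet $v_*$ and a scale $r$. For $g\in\I$ define the \emph{label} $L_j(g)\in X$ to be the $j$-center of $\bg_r(g)$ if there is one, and $[gx_0(r)]v_*$ if not. By \eqref{equiv},
\begin{equation}\label{labels}
L_{j+\varphi(\gamma)}(\gamma g)=\gamma L_j(g)\qquad(\gamma\in\Gamma).
\end{equation}
The frequency with which the label changes across a face is measured by the $\Gamma$-invariant functions
\[
\beta_k(g):=\Av_j\,\mathbf 1\big[L_j(g)\ne L_j(g\iota_k)\big],\qquad k=0,\ldots,3 .
\]
The indicator here depends on $g$ only through the pair $(\bg_r(g),\bg_r(g\iota_k))$, which takes countably many values. So $\beta_k$ is measurable. For the same reason $\Av_j$ may be interchanged with integration of these indicators against any finite measure: the integral is a series that converges uniformly in $j$.

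\begin{lemma}\label{walls}
As $r\to\infty$,
\[
\sum_{k=0}^3\int_{\Gamma\backslash\I}\beta_k(g)\,dg\le8\,\delta(r)+o(1).
\]
\end{lemma}

\begin{proof}
Let $i\ne k$. The ray to $\xi_i$ is asymptotic to the plane of $\Delta_k$, so the distance $d_r$ from $x_i(r)$ to $\iota_kx_i(r)$ tends to zero. If $[gx_i(r)]\ne[g\iota_kx_i(r)]$, then $gx_i(r)$ lies within $d_r$ of the boundary of a Dirichlet tile. These boundaries project to a closed null set in a manifold of finite volume. Hence the set of such $g\in\Gamma\backslash\I$ has measure $o(1)$.

For all remaining $g$, the quadruples $\bg_r(g)$ and $\bg_r(g\iota_k)$ have three entries in common. By Lemma~\ref{unique}, the labels $L_j(g)$ and $L_j(g\iota_k)$ agree whenever both quadruples have a $j$-center. Therefore
\[
\beta_k(g)\le\big(1-\nu(\bg_r(g))\big)+\big(1-\nu(\bg_r(g\iota_k))\big).
\]
The measure on $\Gamma\backslash\I$ is right invariant, so each term on the right integrates to $\delta(r)$. Now sum over $k$.
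\end{proof}

For $x\in\HH$ let $E_x=\{g\in\I:x\in g\Delta\}$. It has measure $v_3$, and up to a null set it is a fundamental domain for the right action of $\Lambda$ on $\I$. Let $\mu_{j,x}$ be the probability measure on $X$ obtained by pushing forward the normalized measure on $E_x$ by $L_j$. In other words, $\mu_{j,x}$ is the distribution of the label seen at $x$ in a random tessellation. By \eqref{labels},
\begin{equation}\label{measures}
\gamma\mu_{j,x}=\mu_{j+\varphi(\gamma),\gamma x}.
\end{equation}
We write $\overline{xy}$ for the geodesic segment from $x$ to $y$.

\begin{lemma}\label{coupling}
For all $x,y\in\HH$,
\[
\|\mu_{j,x}-\mu_{j,y}\|_1\le\frac2{v_3}\sum_{k=0}^3\int_\I\mathbf 1\big[L_j(g)\ne L_j(g\iota_k)\big]\,\mathbf 1\big[\overline{xy}\cap g\Delta_k\ne\emptyset\big]\,dg .
\]
\end{lemma}

\begin{proof}
For almost every $g\in E_x$, the segment $\overline{xy}$ misses the edges of the tessellation determined by $g$, and its endpoints miss the faces. It then passes through finitely many tetrahedra $g_0\Delta,\ldots,g_m\Delta$, where $g_0=g$ and $g_{i+1}=g_i\iota_{k_i}$.

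The map $g\mapsto g_m$ is, up to null sets, a bijection $E_x\to E_y$. It preserves measure because it is piecewise a right translation by elements of $\Lambda$. So $\|\mu_{j,x}-\mu_{j,y}\|_1$ is at most $2/v_3$ times the measure of the set $A$ of those $g\in E_x$ for which $L_j(g_0)\ne L_j(g_m)$.

Send $g\in A$ to the first $g_i$ with $L_j(g_i)\ne L_j(g_{i+1})$. This map is again piecewise a right translation. It is injective off a null set, because $E_x$ is a fundamental domain. It therefore preserves measure. At each point of its image, at least one of the four integrands in the statement equals $1$.
\end{proof}

\section{A graph in the thick part}

Put $\varepsilon=0.1$ and
\[
U:=\{x\in\HH:d(x,\gamma x)\ge\varepsilon\text{ for all }1\ne\gamma\in\Gamma\}.
\]
Meyerhoff \cite{Me} showed that $0.104$ is a Margulis number for every orientable hyperbolic 3-manifold. Hence $\HH-U$ is a locally finite union of open tubes and horoballs with disjoint closures. It follows that $U$ is nonempty and connected, and that $\Gamma\backslash U$ is compact.

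Choose a maximal $\Gamma$-invariant subset of $U$ whose points are pairwise at distance at least $\varepsilon$. Let $\mathcal N$ be the graph on this set in which two points are joined when their distance is at most $2\varepsilon$. By maximality the open $\varepsilon$-balls about the vertices cover $U$, so $\mathcal N$ is connected. The torsion-free group $\Gamma$ acts freely on $\mathcal N$, with finite quotient.

For a vertex $a$ let $B_a$ be the open ball of radius $\varepsilon/2$ about $a$. These balls are pairwise disjoint, and each has volume greater than $5.2\cdot10^{-4}$. For an edge $e=\{a,b\}$ and an ideal triangle $P$, let $w_e(P)$ be the probability that $\overline{xy}$ meets $P$ when $x\in B_a$ and $y\in B_b$ are chosen independently and uniformly.

\begin{lemma}\label{crofton}
For every ideal triangle $P$ we have $\sum_e w_e(P)\le10^5$, where the sum is over all edges of $\mathcal N$.
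\end{lemma}

\begin{proof}
Give the unit tangent bundle of $\HH$ its Liouville measure, with fibers of area $4\pi$. The flux of the geodesic flow through $P$, counting both directions, is $\operatorname{area}(P)\int_{S^2}|\cos\vartheta|=2\pi^2$. So the unit vectors whose geodesic meets $P$ within time $\ell$ have measure $2\pi^2\ell$. Using polar coordinates about $x$, the pairs $(x,y)$ with $d(x,y)\le3\varepsilon$ and $\overline{xy}\cap P\ne\emptyset$ have measure
\[
2\pi^2\int_0^{0.3}\ell\sinh^2\ell\,d\ell<0.042 .
\]
Each edge $\{a,b\}$ gives two sets $B_a\times B_b$ and $B_b\times B_a$ of pairs at distance at most $3\varepsilon$, and all these sets are disjoint. The sum is therefore at most $0.042/\big(2\cdot(5.2\cdot10^{-4})^2\big)<10^5$.
\end{proof}

\section{Proof of Proposition~\ref{defect}}

\begin{proof}
Fix $r$. For vertices $a,b$ of $\mathcal N$ define
\[
\mu^n_a:=\frac1n\sum_{j=1}^n\frac1{\vol(B_a)}\int_{B_a}\mu_{j,x}\,dx,
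\qquad
D(a,b):=\lim_{n\to\omega}\|\mu^n_a-\mu^n_b\|_1 .
\]
By \eqref{measures}, $\|\gamma\mu^n_a-\mu^n_{\gamma a}\|_1\le2|\varphi(\gamma)|/n$. Thus $D$ is a $\Gamma$-invariant pseudometric, and
\begin{equation}\label{displacement}
D(a,\gamma a)=\lim_{n\to\omega}\|\gamma\mu^n_a-\mu^n_a\|_1 .
\end{equation}
Let $\mathcal E$ contain one edge from each $\Gamma$-orbit, and put $\mathcal D=\sum_{\{a,b\}\in\mathcal E}D(a,b)$. We bound $\mathcal D$ from both sides.

For the upper bound, average Lemma~\ref{coupling} over $x\in B_a$, $y\in B_b$ and $j$. For each edge $e=\{a,b\}$ this gives
\[
D(a,b)\le\frac2{v_3}\sum_k\int_\I\beta_k(g)\,w_e(g\Delta_k)\,dg .
\]
The interchange of $\Av_j$ with the integral is allowed because the measure $w_e(g\Delta_k)\,dg$ is finite. Indeed $w_e(\gamma P)=w_{\gamma^{-1}e}(P)$, so its mass is $\int_{\Gamma\backslash\I}\sum_\gamma w_{\gamma e}(g\Delta_k)\,dg$, which is at most $10^5\vol(f)$ by Lemma~\ref{crofton}. Sum over $e\in\mathcal E$ and pass to $\Gamma\backslash\I$ in the same way, using the invariance of $\beta_k$. By Lemmas~\ref{crofton} and~\ref{walls},
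\begin{equation}\label{upper}
\mathcal D\le\frac2{v_3}\sum_k\int_{\Gamma\backslash\I}\beta_k(g)\sum_{\text{all }e}w_e(g\Delta_k)\,dg
\le\frac{2\cdot10^5}{v_3}\big(8\,\delta(r)+o(1)\big).
\end{equation}

For the lower bound, fix a vertex $a$ and a spanning tree of the finite graph $\Gamma\backslash\mathcal N$. The fundamental group of this graph, based at the image of $a$, is generated by finitely many loops that each cross every edge at most twice. Since $\mathcal N$ is connected, these loops map to a generating set $S$ of $\Gamma$. By the triangle inequality, $D(a,sa)\le2\mathcal D$ for every $s\in S$.

The image of $S$ generates $Q$. By Lemma~\ref{gap}, for each $n$ some $s\in S$ moves $\mu^n_a$ by more than $1/20$. As $S$ is finite, a single $s$ does so for a set of $n$ belonging to $\omega$. By \eqref{displacement}, $D(a,sa)\ge1/20$. Therefore $\mathcal D\ge1/40$ at every scale $r$.

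Comparing this with \eqref{upper} gives
\[
\liminf_{r\to\infty}\delta(r)\ge\frac{v_3}{6.4\cdot10^7}>10^{-8}.\qedhere
\]
\end{proof}

\chapter{Compression bodies and dilatation}\label{dilatation}

We keep the assumptions of Section~\ref{model} and write $\lambda=\lambda(f)$. In this chapter we prove:

\begin{proposition}\label{strict}
$\lambda(f_0)<\lambda$.
\end{proposition}

\section{An invariant train track}

By \cite[Theorem 4.1]{PP} there is a connected trivalent train track $\tau\subset\Sigma$ that fills $\Sigma$ and carries $f(\tau)$, and whose incidence matrix is primitive with leading eigenvalue $\lambda$. Sliding the images of switches to switches, we obtain a map $\sigma:\tau\to\tau$ that is homotopic in $\Sigma$ to $f|_\tau$ and takes train paths to train paths. Let $T_{ee'}$ be the number of times that $\sigma(e)$ crosses the edge $e'$. This is the incidence matrix. By the Perron--Frobenius theorem, $\sigma^n(e)$ has $O(\lambda^n)$ edges.

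Since $\tau$ fills, $\pi_1(\tau)\to G$ is onto, and the preimage $\tilde\tau\subset\tilde C$ is connected. Lifting the homotopy gives a lift of $\sigma$ to $\tilde\tau$, which we also call $\sigma$, such that
\begin{equation}\label{twisted}
\sigma(gz)=(tgt^{-1})\,\sigma(z)\qquad(g\in G).
\end{equation}
Call two edges of $\tilde\tau$ \emph{related} if both occur in a path $\sigma^n(e)$, for some edge $e$ of $\tilde\tau$ and some $n$.

\begin{lemma}\label{related}
Any two edges of $\tilde\tau$ are joined by a finite chain of related edges.
\end{lemma}

\begin{proof}
By primitivity and \eqref{twisted}, every edge of $\tilde\tau$ occurs in some $\sigma^n(e)$ in a position other than the first or the last. At a trivalent switch, a train path that arrives along either small half-branch must leave along the large one. So the edges containing the two small half-branches are both related to the edge containing the large one. Since $\tilde\tau$ is connected, the lemma follows.
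\end{proof}

\section{Proof of Proposition~\ref{strict}}

\begin{proof}
Choose a Riemannian metric on $\Sigma_0$ and give the arcs of $Y$ length one. For a sheet $v$ and $z,z'\in\tilde C$, let $d_v(z,z')$ be the distance in $v$ from $\pi_vz$ to $\pi_vz'$. The projection to $v$ of a path in $\tilde Y$ has the same length as the part of that path lying in $v$. So for vertices $a,b$ of $\tilde\tau$, the sum $\sum_vd_v(a,b)$ is at most a fixed constant times the number of edges in any path from $a$ to $b$. We may therefore define pseudometrics on the vertices of $\tilde\tau$ by
\[
\rho_v(a,b):=\Av_n\,\lambda^{-n}d_{t^nv}(\sigma^na,\sigma^nb),\qquad v\in X.
\]
The bound just given, \eqref{twisted}, and the shift invariance of $\Av$ show respectively that
\begin{equation}\label{rho}
\sum_v\rho_v(a,b)<\infty,\qquad\rho_{gv}(ga,gb)=\rho_v(a,b),\qquad\rho_{tv}(\sigma a,\sigma b)=\lambda\,\rho_v(a,b),
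\end{equation}
for $g\in G$. For an edge or an edge path we write $\rho_v$ for the value on its endpoints.

Suppose that $\lambda(f_0)\ge\lambda$. Take a curve $\alpha\subset\Sigma_0$ satisfying \eqref{growth} for $f_0$, and let $h\in G$ represent $\alpha$ and preserve a sheet $v$. Then $t^nht^{-n}$ preserves $t^nv$ and represents $f_0^n(\alpha)$, so it moves every point of $t^nv$ by at least $a_0\lambda^n$. For any vertex $a$ we have $\sigma^n(ha)=(t^nht^{-n})\sigma^na$. Since the projections are $G$-equivariant, it follows that $\rho_v(a,ha)\ge a_0$. By the triangle inequality, $\rho_v$ is positive on some edge.

For an edge $e$ of $\tilde\tau$ put $m(e)=\max_v\rho_v(e)$. By \eqref{rho} the maximum is attained and depends only on the image of $e$ in $\tau$. So $m$ is a nonzero, nonnegative vector indexed by the edges of $\tau$. The triangle inequality and \eqref{rho} give $\lambda m\le Tm$ in every coordinate. Pairing with a positive left eigenvector of $T$ shows that $\lambda m=Tm$. By primitivity, every coordinate of $m$ is positive. Consequently the set
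\[
X(e):=\{v\in X:\rho_v(e)=m(e)\}
\]
is finite and nonempty for every edge $e$. It satisfies $X(ge)=gX(e)$ for $g\in G$.

Let $v\in X(e)$, and let $e_1,\ldots,e_p$ be the edges of $\sigma^n(e)$, listed with repetition. Then
\[
\lambda^nm(e)=\rho_{t^nv}(\sigma^n(e))\le\sum_i\rho_{t^nv}(e_i)\le\sum_im(e_i)=\lambda^nm(e).
\]
Equality holds throughout, so $t^nX(e)\subset X(e_i)$ for every $i$. For large $n$ every $G$-orbit of edges occurs among the $e_i$. Hence all the sets $X(e)$ have the same cardinality, and the inclusions are equalities.

Thus related edges have the same set $X(e)$. By Lemma~\ref{related}, this set does not depend on $e$. It is then a finite, nonempty, $G$-invariant set of sheets, contrary to \eqref{orbits}.
\end{proof}

\chapter{The main theorem}

\begin{theorem}\label{main}
Suppose that $f$ is isotopic to a pseudo-Anosov map and compresses properly to $f_0$. Then
\[
\vol(f_0)\le\vol(f)-10^{-8}\qquad\text{and}\qquad\lambda(f_0)<\lambda(f).
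\]
\end{theorem}

\begin{proof}
If $\Sigma_0$ is empty, then $\vol(f_0)=0$ and $\lambda(f_0)=1<\lambda(f)$. Also $\vol(f)>5\cdot10^{-4}$, since the mapping torus contains an embedded ball of radius $0.05$. If $\Sigma_0$ is nonempty, the first inequality follows from Corollary~\ref{reduction} and Proposition~\ref{defect}, and the second is Proposition~\ref{strict}.
\end{proof}

We can now settle Problem~\ref{problem}.

\begin{corollary}\label{knots}
If $K$ is a hyperbolic fibered knot, $J\le K$ and $J\ne K$, then $\vol(J)\le\vol(K)-10^{-8}$ and $\lambda(J)<\lambda(K)$.
\end{corollary}

\begin{proof}
The monodromy of $K$ is isotopic to a pseudo-Anosov map. If $J$ is the unknot, we argue as in the case $\Sigma_0=\emptyset$ above. Otherwise $J$ is fibered and its fiber is not a disk. Consider the compression given by Theorem~\ref{cg}. If the compression body were a product, the two monodromies would be homotopic, hence isotopic, relative to the boundary, and $J$ would equal $K$. So the compression is proper, and Theorem~\ref{main} applies.
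\end{proof}

In particular, a chain $K_n\le\cdots\le K_1\le K_0$ of distinct hyperbolic knots with $K_0$ fibered has $n\le10^8\vol(K_0)$. This bound does not involve the genus.

Strictness of the second inequality also gives an obstruction to compression that survives in every finite cover.

\begin{corollary}
Let $f$ be a pseudo-Anosov map of a closed surface, with orientable invariant foliations, such that $\lambda(f)$ is Galois conjugate to $\lambda(f)^{-1}$. Then no lift of a nonzero power of $f$ to a finite cover extends over a handlebody, or over any compression body other than a product. Such maps exist in every genus $g\ge2$.
\end{corollary}

\begin{proof}
The hypotheses pass to nonzero powers and to lifts, so it is enough to show that $f$ itself has no proper compression. Suppose that it compresses properly to $f_0$. After squaring, $\lambda=\lambda(f)$ is a simple eigenvalue of $f$ on $H_1(\Sigma;\mathbb R)$, by \cite[Theorem 5.3]{Mc}.

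The kernel of $H_1(\partial C;\mathbb Q)\to H_1(C;\mathbb Q)$ is a $\Phi$-invariant Lagrangian subspace. Let $P\in\mathbb Q[x]$ be the characteristic polynomial of $\Phi$ on it. The eigenvalues of $\Phi$ on $H_1(\partial C)$ are the roots of $P$ together with their inverses. The conjugate numbers $\lambda$ and $\lambda^{-1}$ have equal multiplicity in $P$, so $\lambda$ has even multiplicity on $H_1(\partial C)=H_1(\Sigma)\oplus H_1(\Sigma_0)$. (Strenner \cite{St} uses a similar argument for lifts from nonorientable surfaces.) Therefore $\lambda$ is an eigenvalue of $f_0$, and $\lambda(f_0)\ge\lambda$. This contradicts Theorem~\ref{main}.

For examples, take a double cover of the torus branched at $2g-2$ rational points. Some power of the Anosov map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ lifts to it, and the lift satisfies the hypotheses.
\end{proof}

We close with what remains undone. Our proofs use fiberedness in an essential way, since it supplies the free product $G$ and its projections. They say nothing about Gordon's question when $K$ is not fibered, and we do not know whether a uniform gap holds for all hyperbolic knots. The constant $10^{-8}$ is surely far from the truth. It would be interesting to find the infimum of $\vol(K)-\vol(J)$ over the pairs in Corollary~\ref{knots}, and to know whether it is attained.

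\end{document}
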